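\documentclass{amsart}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{a4wide}

\newtheorem{tthm}{Theorem}[section]
\newtheorem{ccor}[tthm]{Corollary}
\newtheorem{pprop}[tthm]{Proposition}
\newtheorem{ddefi}[tthm]{Definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ham}{\mathrm{Ham}^c}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Contact Squeezing of Cylinders into Balls via Non-Negative Paths]
{Contact Squeezing of Cylinders into Balls in $\R^{2n}\times S^1$ via Non-Negative Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
We show that, for $n$ large, every bounded part of the prequantized cylinder of capacity $R$ in $\R^{2n}\times S^1$ can be squeezed into the prequantized ball of capacity $KR$, where $K$ depends only on $n$. In these dimensions Sandon's contact capacity is therefore, up to a constant factor, the only obstruction to squeezing prequantized convex domains, and contact packings obey no volume bound at any scale.
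\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $B^{2n}(R)=\{\,\pi(|x|^2+|y|^2)<R\,\}$ be the ball of capacity $R$ in $\big(\R^{2n},\omega_0=dx\wedge dy\big)$, and let $C^{2n}(R)=B^2(R)\times\R^{2n-2}$ be the cylinder. These domains illustrate the two basic obstructions to symplectic embeddings. A ball does not fit into a thinner cylinder, by Gromov's theorem \cite{Gr}. A long piece of a cylinder does not fit into a given ball, because its volume is too large. The first obstruction is known to survive in the contact manifold $\big(\R^{2n}\times S^1,\ker(dz-ydx)\big)$, where $S^1=\R/\mathbb{Z}$. This article is about the second one. For $\mathcal{U}\subset\R^{2n}$ we write $\widehat{\mathcal{U}}=\mathcal{U}\times S^1$.

\begin{ddefi}[\cite{EKP}]
An open subset $\mathcal{V}_1$ of $\R^{2n}\times S^1$ can be \textbf{squeezed} into an open subset $\mathcal{V}_2$ if the inclusion of $\overline{\mathcal{V}_1}$ is isotopic, through contact embeddings, to an embedding with image in $\mathcal{V}_2$.
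\end{ddefi}

When $\mathcal{V}_1$ is bounded, such an isotopy extends to a compactly supported contact isotopy of the whole space. Eliashberg, Kim and Polterovich discovered that the possibility of squeezing depends on the scale.

\begin{tthm}[\cite{EKP}, Theorems 1.2 and 1.6]\label{ekp}
If $R_2\leq k\leq R_1$ for a positive integer $k$, then $\widehat{B^{2n}(R_1)}$ cannot be squeezed into $\widehat{C^{2n}(R_2)}$. If $n\geq2$ and $R<1$, then every bounded domain in $\widehat{C^{2n}(R)}$ can be squeezed into $\widehat{B^{2n}(r)}$ for all $r>0$.
\end{tthm}

Later work has recovered more and more of symplectic rigidity at large scale. Sandon \cite{Sa} constructed an integer-valued contact capacity whose value on $\widehat{\mathcal{U}}$ is $\lceil c(\mathcal{U})\rceil$, where $c$ is the Viterbo capacity \cite{V}. Chiu \cite{Chi} and Fraser \cite{Fr} proved that $\widehat{B^{2n}(R_1)}$ cannot be squeezed into $\widehat{B^{2n}(R_2)}$ whenever $1\leq R_2<R_1$ (see also \cite{FSZ}). Zhang \cite{Z} defined a sequence of contact capacities which, on large convex toric domains, are roundings of the Gutt--Hutchings capacities. These results agree with the picture, proposed in \cite{EKP}, in which the length of $S^1$ plays the role of Planck's constant. One may then ask whether contact squeezing of large convex domains reduces to symplectic embedding, and first of all whether it remembers the volume. Our main result is that in high dimensions it does not.

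\begin{tthm}[Squeezing Theorem]\label{main}
There is an integer $n_0$ such that for every $n\geq n_0$ the following holds, with a constant $K=K(n)$. For every $R>0$ and every bounded domain $\mathcal{U}\subset C^{2n}(R)$, the domain $\widehat{\mathcal{U}}$ can be squeezed into $\widehat{B^{2n}(KR)}$.
\end{tthm}

The target does not depend on $\mathcal{U}$, whose volume is arbitrary, and $R$ may be as large as we like. Some constant is needed: comparing the capacities of \cite{Z} for polydiscs and balls gives $K\geq n$. The theorem provides a converse, up to a constant, to the obstruction of \cite{Sa}.

\begin{ccor}\label{convex}
Let $n\geq n_0$ and let $\mathcal{U}_1$, $\mathcal{U}_2$ be bounded convex domains in $\R^{2n}$. For $\widehat{\mathcal{U}_1}$ to be squeezable into $\widehat{\mathcal{U}_2}$ it is necessary that $\lceil c(\mathcal{U}_1)\rceil\leq\lceil c(\mathcal{U}_2)\rceil$, and it is sufficient that $16n^4K\,c(\mathcal{U}_1)\leq c(\mathcal{U}_2)$.
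\end{ccor}

Necessity is proved in \cite[Section 3.6]{Sa}. For sufficiency, John's theorem and the symplectic normal form of ellipsoids give numbers $r_i$ such that an affine symplectic image of $\mathcal{U}_i$ lies between $B^{2n}(r_i)$ and $C^{2n}(4n^2r_i)$. Thus $r_i\leq c(\mathcal{U}_i)\leq4n^2r_i$. The hypothesis implies $4n^2Kr_1\leq r_2$, and Theorem \ref{main} applies.

Since a cylinder contains infinitely many disjoint translates of a ball, we also obtain the following.

\begin{ccor}\label{packing}
Let $n\geq n_0$ and $R>0$. For every integer $N$, the domain $\widehat{B^{2n}(KR)}$ contains $N$ pairwise disjoint images of $\widehat{B^{2n}(R)}$ under compactly supported contact isotopies.
\end{ccor}

For $R\geq1$ none of these $N$ domains can be squeezed into itself, by \cite{Chi} and \cite{Fr}. Corollary \ref{packing} should also be compared with the recent preprint \cite{O}, according to which symplectic packings of a ball by balls are governed for $n\geq3$ by the volume and by Gromov's two-ball inequality.

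The integer $n_0$ produced by our proof is very large, and we have not tried to estimate it. We do not know whether Theorem \ref{main} holds for all $n\geq2$.

The proof has a symplectic part and a contact part. They meet in the \textbf{ball with a tail}
$$
\mathcal{T}(R,\delta):=B^{2n}(R)\,\cup\,\Big(B^{2n-2}(\delta)\times\{\,x_n\geq0,\;y_n^2\leq R\,\}\Big).
$$

\begin{tthm}\label{sympl_tail}
There is an integer $n_0$ such that for every $n\geq n_0$ the following holds, with a constant $K_1=K_1(n)\geq1$. For every $\delta>0$ and every bounded domain $\mathcal{U}\subset C^{2n}(1)$, some compactly supported Hamiltonian diffeomorphism maps $\overline{\mathcal{U}}$ into $\mathcal{T}(K_1,\delta)$.
\end{tthm}

\begin{pprop}\label{cont_tail}
For every $n\geq2$ there are $\delta_0>0$ and $K_2$ such that, for all $R\geq1$, the inclusion of $\widehat{\mathcal{T}(R,\delta_0)}$ is isotopic through contact embeddings to an embedding into $\widehat{B^{2n}(K_2R)}$.
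\end{pprop}

Let us deduce Theorem \ref{main}, with $K=K_1K_2$. For $R<1$ it is contained in Theorem \ref{ekp}. For $R\geq1$, apply Theorem \ref{sympl_tail} with $\delta=\delta_0/R$ and dilate by $\sqrt{R}$. We get a Hamiltonian isotopy that moves $\overline{\mathcal{U}}$ into $\mathcal{T}(K_1R,\delta_0)$. Its lift to $\R^{2n}\times S^1$, followed by the isotopy of Proposition \ref{cont_tail}, is the required squeezing.

Proposition \ref{cont_tail} is a relative form of the small scale flexibility of \cite{EKP}, and its proof is short. The main work is in Theorem \ref{sympl_tail}, which says that a thick domain can store almost all its volume in an arbitrarily thin tail. By a theorem of Guth \cite{Gu} it is enough to treat a polydisc with only one long factor. We view it as the region under the graph of a large non-negative Hamiltonian, and try to manufacture this Hamiltonian out of Hamiltonians with thin support.

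The dimension enters in the following way. In $\C^3$ we can find finitely many flows, each supported in a thin cylinder, whose product has Hamiltonian at least $\varepsilon>0$ on a thick ball. If we run them simultaneously in $\ell$ copies of $\C^3$, the lower bound becomes $\ell\varepsilon$. Each thin flow is available in unlimited amounts, but to repeat the product we have to alternate between them, and every alternation uses up a rotation of an auxiliary plane. The cost of this rotation does not depend on $\ell$. For $\ell$ large we thus produce more than we consume, and the output can be fed back into the process. The feedback requires two further paths. These only get conjugated when they are used, so they can serve indefinitely.

Several of our tools have a history. Non-negative paths and their relation to domains come from Eliashberg and Polterovich \cite{EP} and from \cite{EKP}, and regions under graphs of Hamiltonians were studied by Lalonde and McDuff \cite{LM}. Lemma \ref{rules}(v) is a version for non-negative paths of a trick of Sikorav \cite{Si} in Hofer geometry. Lemma \ref{shift} is the move behind Chekanov's classification of product tori \cite{Che}. Commutators of Hamiltonian diffeomorphisms have been applied to symplectic packing by Edtmair \cite{Ed} and in \cite{O}. Contraction onto an isotropic set is used to bound the contact Hofer norm by Hedicke and Shelukhin \cite{HS}.

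The rest of the article consists of two sections. Section \ref{sympl} is devoted to Theorem \ref{sympl_tail}. In \ref{paths} we set up the calculus of non-negative paths, and in \ref{embeddings} we relate it to embeddings. Thin Hamiltonians are treated in \ref{thin}, the gain coming from the dimension in \ref{gain} and the feedback in \ref{feedback}. The proof is completed in \ref{conclusion}. In Section \ref{contact} we prove Proposition \ref{cont_tail}.

\section{Symplectic Embeddings into a Ball with a Tail}\label{sympl}

We put $m=n-1$ and identify $\R^{2m}$ with $\C^m$. Hamiltonian vector fields are defined by $i_{X_H}\omega_0=-dH$, so that the \textbf{action} $\pi|p_j|^2$ of a coordinate generates the rotation $p_j\mapsto e^{2\pi it}p_j$. Two functions are said to commute if their Poisson bracket vanishes. We write $P(R)=B^2(R)^m$, and $\Ham$ for the group of time-1 maps of compactly supported Hamiltonians. By cutting off the Hamiltonian, the restriction of any Hamiltonian isotopy to a compact set extends to a compactly supported one. We will use this without further comment.

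We also need the suspension construction. If $g_q$ is a family of symplectomorphisms of $\C^m$ with $\partial_qg_q=X_{G_q}\circ g_q$, then
\begin{equation}\label{susp}
(p,q,\eta)\longmapsto\big(g_q(p),\,q,\,\eta+G_q(g_q(p))\big)
\end{equation}
preserves $\omega_0+dq\wedge d\eta$. Indeed, the pullback of $\omega_0$ is $\omega_0-dq\wedge d(G_q\circ g_q)$.

\subsection{Non-negative paths}\label{paths}

Fix a closed ball $W\subset\C^m$ centered at the origin. We denote by $[H]$ the isotopy, starting at the identity, generated by a smooth Hamiltonian $H_t$, $t\in[0,1]$. By a \textbf{path} we will always mean an isotopy $P=\{P_t\}=[H]$ where $H$ is non-negative and supported in $W$. Let $P=[H]$ and $Q=[H']$ be paths and let $g\in\Ham$ be supported in $W$. Then
$$
PQ:=\{P_tQ_t\}=[H_t+H'_t\circ P_t^{-1}]\qquad\text{and}\qquad P^g:=\{gP_tg^{-1}\}=[H_t\circ g^{-1}]
$$
are paths. If $f$ and $f'$ are time-independent and commute, then $[f][f']=[f+f']$.

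\begin{defi}
We write $P\simeq Q$ if $P$ and $Q$ are smoothly homotopic with fixed endpoints through paths. We write $P\preceq Q$ if $Q\simeq PZ$ for some path $Z$.
\end{defi}

In contrast with the order of \cite{EP}, the whole homotopy is required to be non-negative. This is what will produce embeddings, but it means that we may never cancel a factor. Both relations persist when $W$ is enlarged.

\begin{lemma}\label{rules}
Paths have the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $PQ\simeq Q^{P_1}P$ and $PQ\simeq QP^{Q_1^{-1}}$.
\item The relation $\preceq$ is transitive. If $P\preceq P'$ and $Q\preceq Q'$ then $PQ\preceq P'Q'$.
\item If $H\leq H'$ then $[H]\preceq[H']$.
\item Deleting factors from a product gives a smaller path. Moreover $Q^{P_1}\preceq PQ$.
\item If $g=Q_1$ then $P^{g^j}\cdots P^{g^2}P^{g}\preceq Q^jP^j$ for every integer $j\geq1$.
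\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $a$, $b$ be smooth non-decreasing maps of $[0,1]$ onto itself. Such pairs form a convex set, so $PQ\simeq\{P_{a(t)}Q_{b(t)}\}$ and $Q^{P_1}P\simeq\{P_1Q_{b(t)}P_1^{-1}P_{a(t)}\}$. The two right hand sides coincide if $a=1$ on $[\frac12,1]$ and $b=0$ on $[0,\frac12]$. The second relation is the first one for the pair $Q$, $P^{Q_1^{-1}}$.

(ii) Homotopies can be multiplied, so $\simeq$ is compatible with products. This gives transitivity. If $P'\simeq PZ$ and $Q'\simeq QZ'$, then $P'Q'\simeq PZQZ'\simeq PQZ^{Q_1^{-1}}Z'$ by (i).

(iii) The isotopy $[H]^{-1}[H']$ is generated by $(H'_t-H_t)\circ[H]_t\geq0$.

(iv) The constant path is $\preceq$ every path. Now use (ii), and for the last claim (i).

(v) By (iv) we have $QP^j\succeq(P^g)^j$. Thus $Q^jP^j\succeq Q^{j-1}(P^g)^{j-1}P^g$, and we conclude by induction on $j$, applied to $P^g$.
\end{proof}

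\begin{lemma}\label{realize}
Let $g\in\Ham$ and let $X\subset\C^m$ be compact. If $W$ is large enough, there is a path whose endpoint agrees with $g$ on $X$.
\end{lemma}

\begin{proof}
Take a Hamiltonian generating $g$, and an open ball containing its support and $X$. Add a large multiple of a non-negative bump function that equals $1$ on this ball. The flow on the ball does not change.
\end{proof}

\subsection{From paths to embeddings}\label{embeddings}

We use on $\R^{2n}=\C^m\times\R^2$ the coordinates $(p,q,\eta)$ with $(x_n,y_n)=(\eta,-q)$, so that $dx_n\wedge dy_n=dq\wedge d\eta$. To a path $[H]$ with $H_t=0$ for $t$ near $0$ and $1$ we associate the region
$$
\mathcal{D}(H):=\{\,(p,q,\eta)\in W\times[0,1]\times\R\;|\;0\leq\eta\leq1+H_q(p)\,\}.
$$
Fix a smooth map $\sigma$ of $[0,1]$ onto itself which is constant near $0$ and near $1$, with $0\leq\sigma'\leq2$ everywhere and $\sigma'\geq1$ on $[\frac14,\frac34]$.

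\begin{prop}\label{embed}
Let $H$ be as above and suppose that $[f]\preceq[H]$, where $f$ is time-independent and $f\geq T>0$ on a set $X$. Then a compactly supported Hamiltonian diffeomorphism of $\R^{2n}$ maps $X\times[\frac14,\frac34]\times[0,T]$ into $\mathcal{D}(H)$.
\end{prop}

\begin{proof}
There is a homotopy from some path $[f]Z$, whose Hamiltonian is at least $f$, to $[H]$. Reparametrize all its paths by $\sigma$, and continue the homotopy by reparametrizing $[H]$ with convex combinations of $\sigma$ and the identity. We obtain paths $P^s=[H^s]$, $s\in[0,1]$, with a common endpoint, such that $H^1=H$, all $H^s_t$ vanish for $t$ near $0$ and $1$, and $H^0_t\geq f$ for $t\in[\frac14,\frac34]$. It is enough to map $\mathcal{D}(H^0)$ onto $\mathcal{D}(H^1)$.

Put $g^s_q=P^s_q(P^0_q)^{-1}$. This is the identity for $q$ near $0$ and $1$. For $q\notin[0,1]$ we set $g^s_q=\mathrm{id}$ and $H^s_q=0$. As a family in $q$, $g^s_q$ is generated by $H^s_q-H^0_q\circ(g^s_q)^{-1}$. By (\ref{susp}),
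$$
\Psi_s(p,q,\eta)=\big(g^s_q(p),\,q,\,\eta+H^s_q(g^s_q(p))-H^0_q(p)\big)
$$
is a symplectic, hence Hamiltonian, isotopy of $\R^{2n}$. It sends the graph $\{\eta=1+H^0\}$ to the graph $\{\eta=1+H^s\}$. Since it preserves $q$, its Hamiltonian is independent of $\eta$, and we may take this Hamiltonian to vanish for $(p,q)\notin W\times[0,1]$.

Multiply the Hamiltonian by a function of $\eta$ that is $0$ for $\eta\leq\frac13$ and $1$ for $\eta\geq\frac23$. The resulting vector field is bounded, so it has a global flow. This flow agrees with $\Psi_s$ on $\{\eta=1+H^0\}$, because $H^s\geq0$, and it is the identity outside $W\times[0,1]\times[\frac13,\infty)$. Its time-1 map therefore sends the region below the first graph to the region below the last one, and $\mathcal{D}(H^0)$ onto $\mathcal{D}(H^1)$.
\end{proof}

\subsection{Hamiltonians with thin support}\label{thin}

For $(u,v)\in\C^2\times\C$ let $I_1$, $I_2$, $J$ be the actions of $u_1$, $u_2$, $v$, and let $\theta=\arg(v)/2\pi$. We put $d=I_2-I_1$ and
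$$
\mathcal{Q}:=\{\,u\in\C^2\;|\;I_1<3,\;5<I_2<30\,\}.
$$
On $\mathcal{Q}$ we have $2<d<30$ and $I_1+I_2<33$. Since $5<(4\pm\sqrt2)^2<30$, the set $\mathcal{Q}$ contains the translate of $\overline{B^4(2)}$ by $(0,4/\sqrt{\pi})$.

\begin{lemma}\label{shift}
There is a constant $E>33$ such that the map
$$
\Theta(u_1,u_2,\theta,J)=\big(e^{2\pi i\theta}u_1,\,e^{-2\pi i\theta}u_2,\,\theta,\,J+d\big)
$$
agrees with an element of $\Ham(\C^3)$ on any given compact subset of $\{\,I_1+I_2\leq33,\;J\geq E\,\}$.
\end{lemma}

\begin{proof}
As $SU(2)$ is simply connected, there is a smooth family of loops $\gamma_s(\theta)$ in $SU(2)$ with $\gamma_0=1$ and $\gamma_1(\theta)=\mathrm{diag}(e^{2\pi i\theta},e^{-2\pi i\theta})$. Let $G^s_\theta$ be the quadratic Hamiltonian of the vector field $(\partial_\theta\gamma_s)\gamma_s^{-1}$, so that $G^1_\theta=-d$. By (\ref{susp}) with $(q,\eta)=(\theta,-J)$, the maps
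$$
(u,\theta,J)\longmapsto\big(\gamma_s(\theta)u,\,\theta,\,J-G^s_\theta(\gamma_s(\theta)u)\big)
$$
form a symplectic isotopy of $\C^2\times S^1\times\R$ from the identity to $\Theta$. It is Hamiltonian, because it fixes pointwise the deformation retract $\{u=0\}$. Choose $E$ larger than all values of $|G^s_\theta|$ on $\{I_1+I_2\leq33\}$. Then the trajectories of the given set stay in $\{J>0\}=\C^2\times(\C\setminus0)$.
\end{proof}

Fix a smooth function $h:\C^m\rightarrow[0,1]$ supported in $P(1)$ and equal to $1$ on $P(\frac12)$. Set $h_j(p)=h(2^{j/2}p)$. Thus $h_j$ is supported in $P(2^{-j})$, and $h_1=1$ on $P(\frac14)$.

\begin{defi}
A smooth compactly supported function $f\geq0$ on $\C^m$ is \textbf{absorbed} if there are a ball $W$ and a path $A$ with the following property: for every $T>0$ there is a $T'>0$ such that $[Tf]\preceq A\,[T'h_1]$.
\end{defi}

It is essential that $W$ and $A$ do not depend on $T$. Our goal is to show that for large $m$ the function $h$ is absorbed.

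\begin{lemma}\label{absorbed}
Let $f$ and $f'$ be non-negative and compactly supported.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item If $f'$ is absorbed and $f$ is bounded by a multiple of $f'$, then $f$ is absorbed. In particular this holds if $f$ is supported in $P(\frac14)$.
\item If $f$ is absorbed and $g\in\Ham$, then $f\circ g^{-1}$ is absorbed.
\item If $f$ and $f'$ are absorbed and commute, then $f+f'$ is absorbed.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) This follows from Lemma \ref{rules}(iii), and from the fact that $h_1$ is absorbed.

(ii) By Lemma \ref{realize} there is a path $Q$ with $Q_1=g$ on $\supp f$. Then $[Tf\circ g^{-1}]\preceq Q[Tf]\preceq QA[T'h_1]$.

(iii) We have $[T(f+f')]=[Tf][Tf']\preceq A[T'h_1]A'[T''h_1]$. Multiplying $A'$ on the right by a fixed path given by Lemma \ref{realize}, we may assume that its endpoint is the identity on $\supp h_1$. Then $[T'h_1]A'\simeq A'[T'h_1]$ by Lemma \ref{rules}(i), and so $[T(f+f')]\preceq AA'[(T'+T'')h_1]$.
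\end{proof}

Put $\delta_1=1/(2E+62)$. Note that this number does not depend on $m$.

\begin{prop}\label{thin_absorbed}
Every compactly supported function $f\geq0$ whose support lies in a unitary image of $B^4(\delta_1)\times\C^{m-2}$ is absorbed.
\end{prop}

\begin{proof}
We measure all actions in units of $\delta_1/2$. Then $B^4(\delta_1)$ becomes $B^4(2)$ and $P(\frac14)$ becomes $P(E+31)$. Lemma \ref{shift} holds in these units too, since conjugation by a dilation preserves $\Ham$. By Lemma \ref{absorbed}(ii) we may assume that $f$ is supported in $\mathcal{Q}\times\C^{m-2}$.

Consider an orbit of the standard torus $T^m$ in this set. Suppose that one of the last $m-2$ coordinates has action $J>E+30$ on it. Applying $\Theta^{-1}$ to $u$ and to this coordinate, we move the orbit to the one where $J$ is replaced by $J-d$ and all other actions are unchanged. Since $d>2$, after finitely many steps we have an element of $\Ham$ that moves the orbit into $P(E+31)$. It also moves a $T^m$-invariant neighborhood of the orbit there. By Lemma \ref{absorbed}(i)-(ii), non-negative functions with compact support in this neighborhood are absorbed.

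By compactness, $f$ is bounded by a finite sum of such functions, each depending only on the actions. They commute with each other, so Lemma \ref{absorbed}(iii) and (i) finish the proof.
\end{proof}

\subsection{The gain coming from the dimension}\label{gain}

In the next lemma we use the notation $[b]$ also for functions whose support is not compact.

\begin{lemma}\label{cover}
There are $\varepsilon>0$, an integer $k\geq2$ and smooth functions $b_1,\dots,b_k:\C^3\rightarrow[0,\infty)$ with the following properties. Each $b_j$ is supported in a unitary image of $B^4(\delta_1)\times\C$, and its flow preserves $|w|$. The Hamiltonian of $[b_k]\cdots[b_1]$ is at least $\varepsilon$ on $[0,1]\times\overline{B^6(4)}$.
\end{lemma}

\begin{proof}
Let $\beta\geq0$ be supported in $(-\delta_1,\delta_1)$, with $\beta(0)=3$. For a complex line $l$ through the origin put $\beta_l(w)=\beta\big(\pi\,\mathrm{dist}(w,l)^2\big)$. The flow of $\beta_l$ rotates the component orthogonal to $l$, so it preserves $|w|$. Choose lines $l_1,\dots,l_k$ such that $\sum_j\beta_{l_j}\geq2$ on $\overline{B^6(4)}$, and let $b_j=\varepsilon\beta_{l_j}$. The Hamiltonian of the product has the form $\varepsilon\sum_j\beta_{l_j}\circ\psi_{j,t}$, where the $\psi_{j,t}$ tend uniformly to the identity on the ball as $\varepsilon\rightarrow0$. Any small enough $\varepsilon$ will do.
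\end{proof}

We now make some choices in the plane $\C$, with coordinate $v$ and action $J$. Let $r$ be the rotation by $2\pi/k$ around the origin, that is, the time-1 map of $J/k$. We fix:
\begin{itemize}
\item an open round disc $D$ of area $E+32$, whose center $v_0$ is so far from the origin that the discs $r^j(\overline{D})$, $1\leq j\leq k$, are pairwise disjoint and lie in $\{J>E+1\}$;
\item a compactly supported function $\chi\geq0$, equal to $1$ on $D$, such that the functions $\chi\circ r^j$, $1\leq j\leq k$, have disjoint supports;
\item an integer $N$ and functions $G\geq0$ and $0\leq a\leq1$ of $J$, supported in $\{E+1<J<N\}$, such that $G=J/k$ on an open annulus containing the discs $r^j(\overline{D})$ and $a=1$ on $\supp G$.
\end{itemize}
In particular $a=1$ on $D$. Put $S=k\max G$, so that $kG\leq Sa$, and choose an integer $\ell_0$ with
\begin{equation}\label{threshold}
\ell_0\,\varepsilon\geq2NS.
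\end{equation}
None of these data involves $m$. We define $n_0=3\ell_0+4$, and assume for the rest of Section \ref{sympl} that $n\geq n_0$.

Then $m=3+e+3\ell$ with $e\in\{0,1,2\}$ and $\ell\geq\ell_0$. We write points of $\C^m$ as $(u,w,v)$, where $u\in\C^2$, $v\in\C$ and
$$
w=(w_0,w_1,\dots,w_\ell)\in\C^e\times(\C^3)^\ell.
$$
Let $\rho_i=\pi|w_i|^2$ and $Y=\{\,(u,w)\;|\;u\in\mathcal{Q},\;\rho_i<4\text{ for all }i\,\}$. A function on $\C^m$ will be called \textbf{toric} if it is a smooth function of $I_1,I_2,\rho_0,\dots,\rho_\ell$ and $J$. Toric functions commute with each other. A \textbf{cutoff} is a smooth function $\zeta$ of $I_1,I_2,\rho_0,\dots,\rho_\ell$ with values in $[0,1]$ which, as a function of $(u,w)$, has compact support in $Y$. We say that $\zeta'$ is \textbf{subordinate} to $\zeta$ if $\zeta=1$ near $\supp\zeta'$.

Let $Y_0\subset Y$ be the product of the translate of $\overline{B^4(2)}$ contained in $\mathcal{Q}$ with $\{\,\rho_i\leq3\text{ for all }i\,\}$. Fix a cutoff $\zeta_0$ equal to $1$ near $Y_0$, and define
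$$
F(u,w,v):=\sum_{j=1}^k\sum_{i=1}^\ell\zeta_0(u,w)\,\chi(r^jv)\,b_j(w_i).
$$

\begin{lemma}\label{reservoir}
The function $F$ is absorbed.
\end{lemma}

\begin{proof}
Each summand is absorbed by Proposition \ref{thin_absorbed}. Summands with different $j$ have disjoint supports. Summands with the same $j$ commute, because the functions $\zeta_0$, $\chi\circ r^j$, $b_j(w_1),\dots,b_j(w_\ell)$ commute pairwise. Now apply Lemma \ref{absorbed}(iii).
\end{proof}

Let $c_0:\R\rightarrow[0,1]$ be smooth, supported in $(E,E+32)$ and equal to $1$ on $[E+1,E+31]$. The function $c_D(v):=c_0(\pi|v-v_0|^2)$ is supported in $D$. The point of the next estimate is that $\ell$ appears on the left, while the amount of $G$ on the right does not depend on it.

\begin{prop}\label{seed}
Let $\zeta$ be subordinate to $\zeta_0$ and $\zeta'$ subordinate to $\zeta$. Then for every positive integer $M$
$$
[M\ell\varepsilon\,\zeta'c_D]\;\preceq\;[kM\,\zeta G]\,[kMF].
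$$
\end{prop}

\begin{proof}
Let $g$ be the time-1 map of $\zeta G$. By Lemma \ref{rules}(v),
$$
[kM\,\zeta G]\,[kMF]\;\succeq\;\Pi:=[F\circ g^{-kM}]\cdots[F\circ g^{-2}]\,[F\circ g^{-1}].
$$
Let $O\subset Y$ be the interior of $\{\zeta=1\}$. On $O\times D$ we have $\zeta_0=1$ and $g^{-j}(u,w,v)=(u,w,r^{-j}v)$. Hence
$$
F\circ g^{-j}=\sum_{i=1}^\ell b_j(w_i)\qquad\text{on }O\times D,
$$
where the index of $b_j$ is read modulo $k$. The flow of the right hand side preserves $u$, $v$ and all $\rho_i$, so it preserves the open set $O\times D$. Therefore $\Pi$ preserves this set, and acts there on each of $w_1,\dots,w_\ell$ as $([b_k]\cdots[b_1])^M$. By the product formula and Lemma \ref{cover}, each $w_i$ contributes at least $M\varepsilon$ to the Hamiltonian of $\Pi$. This Hamiltonian is thus at least $M\ell\varepsilon$ on $O\times D$, which contains the support of $\zeta'c_D$, and it is non-negative elsewhere. We conclude by Lemma \ref{rules}(iii).
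\end{proof}

\subsection{The feedback}\label{feedback}

The output of Proposition \ref{seed} lives over the disc $D$, whereas its input $G$ lives over a large annulus. To close the cycle we translate $D$ to the origin, and then spread the output over the annulus by means of $\Theta$. For $0\leq j\leq N$ consider the toric function
$$
c_j:=c_0(J-jd).
$$
If $u\in\mathcal{Q}$ and $E+1<J<N$, then $j=\lfloor(J-E-1)/d\rfloor$ satisfies $0\leq j<N$ and $J-jd\in[E+1,E+31]$. Thus
\begin{equation}\label{spread}
c_0+\dots+c_{N-1}\geq a\qquad\text{on }Y\times\C.
\end{equation}

\begin{defi}
A path $\Lambda$ is \textbf{translating} if $(\zeta c_D)\circ\Lambda_1^{-1}=\zeta c_0$ for all cutoffs $\zeta$. A path $\Gamma$ is \textbf{shifting} if $(\zeta c_j)\circ\Gamma_1^{-1}=\zeta c_{j+1}$ for all cutoffs $\zeta$ and all $0\leq j<N$.
\end{defi}

Such paths exist by Lemma \ref{realize}. For $\Lambda$ we use the translation $v\mapsto v-v_0$ on $\overline{Y}\times\overline{D}$. For $\Gamma$ we use the map $\Theta$ of Lemma \ref{shift}, acting trivially on $w$, on $\overline{Y}\times\{E\leq J\leq E+32+30N\}$. We fix a ball $W$ large enough for these two paths and for Lemma \ref{reservoir}, and containing $\overline{Y}\times\{J\leq E+32+30N\}$. All paths and homotopies in Proposition \ref{seed} and in the rest of this subsection are then supported in $W$.

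\begin{lemma}\label{reuse}
If $\Gamma$ is shifting and $\varphi$ is the time-1 map of a toric function supported in $W$, then $\Gamma^\varphi$ is shifting. If $\Lambda$ is translating and $\psi$ is the time-1 map of a multiple of $\zeta'a$, for a cutoff $\zeta'$, then $\Lambda^\psi$ is translating.
\end{lemma}

\begin{proof}
The functions $\zeta c_j$ are toric, so they are preserved by $\varphi$ and by $\psi$. It remains to see that $\psi$ preserves $\zeta c_D$. Near the support of $\zeta c_D$ we have $a=1$, and $\zeta'$ commutes with both $\zeta$ and $c_D$. Hence $\zeta'a$ commutes with $\zeta c_D$.
\end{proof}

\begin{prop}[Doubling]\label{doubling}
Let $\zeta$, $\zeta'$ and $M$ be as in Proposition \ref{seed}. For any shifting path $\Gamma$ and translating path $\Lambda$ there are a shifting path $\Gamma'$ and a translating path $\Lambda'$ such that
$$
\Gamma'\Lambda'\,[2MS\,\zeta'a]\;\preceq\;\Gamma\Lambda\,[MS\,\zeta a]\,[kMF].
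$$
\end{prop}

\begin{proof}
Put $f_j=2MS\,\zeta'c_j$. From $kG\leq Sa$, Proposition \ref{seed} and (\ref{threshold}) we get
$$
[MS\,\zeta a]\,[kMF]\;\succeq\;[M\ell\varepsilon\,\zeta'c_D]\;\succeq\;[2MNS\,\zeta'c_D].
$$
Since $\Lambda$ is translating, Lemma \ref{rules}(i) gives $\Lambda\,[2MNS\,\zeta'c_D]\simeq[Nf_0]\,\Lambda$. Hence
\begin{equation}\label{half}
\Gamma\Lambda\,[MS\,\zeta a]\,[kMF]\;\succeq\;\Gamma\,[Nf_0]\,\Lambda.
\end{equation}
Now let $f\geq0$ be toric and supported in $W$, let $0\leq j<N$, and let $\varphi$ be the time-1 map of $f_{j+1}$. Using twice the first relation of Lemma \ref{rules}(i) we find
$$
\Gamma\,[f_j+f]=\Gamma\,[f_j]\,[f]\;\simeq\;[f_{j+1}]\,\Gamma\,[f]\;\simeq\;\Gamma^\varphi\,[f_{j+1}]\,[f]=\Gamma^\varphi\,[f_{j+1}+f].
$$
The path $\Gamma^\varphi$ is again shifting, so this step can be repeated. Write $Nf_0$ as a sum of $N$ copies of $f_0$, numbered from $0$ to $N-1$, and apply the step $j$ times to the $j$-th copy. By (\ref{spread}) we obtain a shifting path $\Gamma'$ with
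$$
\Gamma\,[Nf_0]\;\simeq\;\Gamma'\,[f_0+\dots+f_{N-1}]\;\succeq\;\Gamma'\,[2MS\,\zeta'a].
$$
Finally $[2MS\,\zeta'a]\,\Lambda\simeq\Lambda'\,[2MS\,\zeta'a]$ by Lemma \ref{rules}(i), where $\Lambda'$ is translating by Lemma \ref{reuse}. Inserting the last two relations in (\ref{half}) proves the claim.
\end{proof}

\begin{thm}\label{h_absorbed}
For $n\geq n_0$ the function $h$ is absorbed.
\end{thm}

\begin{proof}
Choose cutoffs $\zeta_1,\zeta_2,\dots$, all equal to $1$ near $Y_0$, with $\zeta_{i+1}$ subordinate to $\zeta_i$ for $i\geq0$. Some translate $h'$ of $h$ is supported in $Y_0\times D$, and so $h'\leq\zeta_ia$ for all $i$. Fix a shifting path $\Gamma$ and a translating path $\Lambda$, and apply Proposition \ref{doubling} successively with $M=1,2,\dots,2^{i-1}$. For some paths $\Gamma'$ and $\Lambda'$, depending on $i$, we get
$$
[2^iSh']\;\preceq\;\Gamma'\Lambda'\,[2^iS\,\zeta_{i+1}a]\;\preceq\;\Gamma\Lambda\,[S\,\zeta_1a]\,[k(2^i-1)F].
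$$
By Lemma \ref{reservoir} the last factor is $\preceq A[T'h_1]$, with $A$ independent of $i$. The path $\Gamma\Lambda[S\zeta_1a]A$ and the ball $W$ do not depend on $i$ either. Thus $h'$ is absorbed, and so is $h$ by Lemma \ref{absorbed}(ii).
\end{proof}

\subsection{Proof of Theorem \ref{sympl_tail}}\label{conclusion}

We first iterate Theorem \ref{h_absorbed} over smaller and smaller scales. Let $W$ and $A$ be the ball and the path that it provides. Conjugation by a dilation sends $[H]$ to
$$
[H]^{(j)}:=\big[\,2^{-j}H_t(2^{j/2}\,\cdot\,)\,\big].
$$
This operation respects products and homotopies, and keeps supports inside $W$. So for every $T$ there is a $T'$ with $[Th_j]\preceq A^{(j)}[T'h_{j+1}]$. By induction, for all $T$ and $j\geq1$ there is a $T'$ such that
$$
[Th]\;\preceq\;A^{(0)}A^{(1)}\cdots A^{(j-1)}\,[T'h_j].
$$
Let $\mu$ be twice the maximum of the Hamiltonian of $A$. The Hamiltonian of $A^{(0)}\cdots A^{(j-1)}$ is supported in $W$ and, by summing a geometric series, bounded by $\mu$. Fix a function $0\leq f\leq\mu$ that equals $\mu$ on $W$ and is supported in a larger ball $W'$. Working in $W'$, we have
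$$
[Th]\;\preceq\;[f+T'h_j]\;\simeq\;[H],\qquad H_t:=\sigma'(t)\,(f+T'h_j).
$$
By Proposition \ref{embed}, the set $P(\frac12)\times[\frac14,\frac34]\times[0,T]$ can be moved into
$$
\mathcal{D}(H)\;\subset\;\big(W'\times[0,1]\times[0,1+2\mu]\big)\;\cup\;\big(P(2^{-j})\times[0,1]\times[0,\infty)\big).
$$
The first set on the right lies in a ball $B^{2n}(K')$, where $K'\geq1$ is independent of $T$ and $j$. Given $\delta>0$, choose $j$ with $m2^{-j}<\delta$. Then $\mathcal{D}(H)\subset\mathcal{T}(K',\delta)$. A disc of area $T/4$ can be moved into the rectangle $[\frac14,\frac34]\times[0,T]$ by a Hamiltonian isotopy of the plane, and $T$ is arbitrary. We have therefore proved the following.

\begin{prop}\label{polydisc}
For all $T>0$ and $\delta>0$, some compactly supported Hamiltonian diffeomorphism of $\R^{2n}$ maps $P(\frac14)\times B^2(T)$ into $\mathcal{T}(K',\delta)$.
\end{prop}

To pass from polydiscs with one long factor to the cylinder we use Guth's theorem, which we state in terms of areas.

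\begin{thm}[\cite{Gu}, Theorem 1]\label{guth}
There is a constant $K_0=K_0(n)$ with the following property. Suppose that $R_1\leq\dots\leq R_n$ and $R'_1\leq\dots\leq R'_n$ satisfy $K_0R_1\leq R'_1$ and $K_0R_1\cdots R_n\leq R'_1\cdots R'_n$. Then $\prod_iB^2(R_i)$ embeds symplectically into $\prod_iB^2(R'_i)$.
\end{thm}

Let $\mathcal{U}\subset C^{2n}(1)$ be bounded. Its closure lies in a polydisc whose smallest factor has area $2$. By Theorem \ref{guth} this polydisc has a symplectic embedding $\phi$ into $P(2K_0)\times B^2(T)$, for $T$ large. The embeddings $p\mapsto\phi(0)+(\phi(tp)-\phi(0))/t$ connect $\phi$ to an affine symplectic map, and hence to the inclusion. Since the polydisc is simply connected this isotopy is Hamiltonian, so $\phi$ agrees on $\overline{\mathcal{U}}$ with a compactly supported Hamiltonian diffeomorphism. Proposition \ref{polydisc}, dilated by $\sqrt{8K_0}$, now gives Theorem \ref{sympl_tail} with $K_1=8K_0K'$. \qed

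\section{Contact Squeezing of the Tail in $\R^{2n}\times S^1$}\label{contact}

In this section $n\geq2$ is arbitrary, and $m=n-1$ as before. We put $V=\R^{2m}\times S^1$ and denote by $\alpha=dz-ydx$ its contact form. We need two standard results, for which we refer to \cite[Theorems 2.5.8 and 2.6.12]{Ge}. The first is that a neighborhood of a closed isotropic submanifold is determined by the submanifold and its conformal symplectic normal bundle. In particular any two isotropic circles in contact manifolds of the same dimension have contactomorphic neighborhoods, when the contact structures are cooriented. The second is that an isotopy of closed contact submanifolds, for example of transverse circles, is induced by a compactly supported contact isotopy.

\subsection{Contracting a thin solid torus}\label{contracting}

\begin{lemma}\label{contraction}
There are constants $\delta_0>0$ and $K_3$, a bounded open set $\mathcal{N}\subset V$ containing $\widehat{B^{2m}(\delta_0)}$, and a contact vector field $X$ on $\mathcal{N}$ with the following properties. The flow $g_\tau:\mathcal{N}\rightarrow\mathcal{N}$ of $X$ is defined for all $\tau\geq0$. If we write $g_\tau^\ast\alpha=\kappa_\tau\alpha$, then
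$$
0<\kappa_\tau\leq K_3e^{-\tau}\qquad\text{and}\qquad|\alpha(X)\circ g_\tau|\leq K_3e^{-\tau}.
$$
\end{lemma}

\begin{proof}
For $0\leq b\leq b_0:=1/\sqrt{\pi}$ consider the embedded circle $\gamma_b$ in $V$ given by
$$
x_1=b\sin2\pi t,\qquad y_1=b\cos2\pi t,\qquad z=t+\tfrac{b^2}{4}\sin4\pi t,
$$
with all other coordinates equal to zero. We have $\alpha(\dot\gamma_b)=1-\pi b^2$. Thus $\gamma_b$ is transverse for $b<b_0$, the circle $\gamma_{b_0}$ is isotropic, and $\gamma_0=\{0\}\times S^1$. By extending the transverse isotopy we see that $\gamma_0$ can be moved into any given neighborhood of $\gamma_{b_0}$ by a contactomorphism of $V$.

A neighborhood of $\gamma_{b_0}$ is contactomorphic to a neighborhood of $S^1\times\{0\}$ in $S^1\times\R^{2m}$, with coordinates $(\theta,s,z',x',y')$, $x',y'\in\R^{m-1}$, and contact form $\alpha'=dz'-s\,d\theta-y'dx'$. The flow
$$
g_\tau(\theta,s,z',x',y')=\big(\theta,\,e^{-\tau}s,\,e^{-\tau}z',\,e^{-\tau/2}x',\,e^{-\tau/2}y'\big)
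$$
satisfies $g_\tau^\ast\alpha'=e^{-\tau}\alpha'$, and for $\tau\geq0$ it maps every round tube around $S^1\times\{0\}$ into itself. Take such an open tube, with compact closure in the above neighborhood. By the first paragraph we can identify it, together with its closure, with a subset $\mathcal{N}$ of $V$ containing $\gamma_0$. Then $\mathcal{N}$ contains $\widehat{B^{2m}(\delta_0)}$ for some $\delta_0>0$.

Let $X$ be the generator of $g_\tau$. On $\mathcal{N}$ we have $\alpha=f\alpha'$, where $f$ has constant sign and $f$, $1/f$ and $\alpha'(X)$ are bounded. The estimates follow from
$$
\kappa_\tau=e^{-\tau}\,\frac{f\circ g_\tau}{f}\qquad\text{and}\qquad\alpha(X)\circ g_\tau=e^{-\tau}\,(f\circ g_\tau)\,\alpha'(X).
$$
\end{proof}

\subsection{Proof of Proposition \ref{cont_tail}}\label{retracting}

We run the flow of Lemma \ref{contraction} for longer and longer times as we move out along the tail, and use the decay of the conformal factor to compress the tail to finite length.

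Write points of $\R^{2n}\times S^1=V\times\R^2$ as $(p,x_n,y_n)$, so that the contact form is $\alpha-y_ndx_n$. Let $R\geq1$. Choose a smooth function $\beta$ on $\R$ that vanishes on $(-\infty,\sqrt{R}\,]$, with $0\leq\beta'\leq1$ everywhere and $\beta'=1$ on $[\sqrt{R}+1,\infty)$. For $s\in[0,1]$ put
$$
\tau=s\beta(x_n)\qquad\text{and}\qquad\lambda_s(x_n)=\int_0^{x_n}e^{-s\beta(t)}\,dt,
$$
and define on $\mathcal{N}\times\R^2$ the map
$$
\Xi_s(p,x_n,y_n)=\Big(g_\tau(p),\;\lambda_s(x_n),\;e^{\tau}\big(\kappa_\tau(p)\,y_n+s\beta'(x_n)\,\alpha(X)(g_\tau(p))\big)\Big).
$$
Since $d\lambda_s=e^{-\tau}dx_n$, we have
\begin{align*}
\Xi_s^\ast(\alpha-y_ndx_n)&=\kappa_\tau\alpha+s\beta'\,(\alpha(X)\circ g_\tau)\,dx_n-\big(\kappa_\tau y_n+s\beta'\,\alpha(X)\circ g_\tau\big)\,dx_n\\
&=\kappa_\tau\,(\alpha-y_ndx_n).
\end{align*}
The map $\Xi_s$ is the identity where $x_n\leq\sqrt{R}$. It therefore extends by the identity to the open set $\{x_n<\sqrt{R}\,\}\cup(\mathcal{N}\times\R^2)$, which contains $\widehat{\mathcal{T}(R,\delta_0)}$. The extension is injective: from the image of a point we recover first $x_n$, because $\lambda_s$ is strictly increasing, then $p$, and then $y_n$. Thus $\Xi_s$ is an isotopy of contact embeddings, and $\Xi_0$ is the inclusion.

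The map $\Xi_1$ fixes $\widehat{B^{2n}(R)}$. On the tail we have $0\leq\lambda_1\leq\sqrt{R}+2$ and $|y_n|\leq\sqrt{R}$. By the estimates of Lemma \ref{contraction}, the image of the tail lies in
$$
\mathcal{N}\times\big\{\,0\leq x_n\leq\sqrt{R}+2,\;\;|y_n|\leq K_3(\sqrt{R}+1)\,\big\}.
$$
As $\mathcal{N}$ is bounded and $R\geq1$, this set is contained in $\widehat{B^{2n}(K_2R)}$ for a constant $K_2\geq1$ that depends only on $n$. This proves Proposition \ref{cont_tail}, and with it Theorem \ref{main}. \qed

\end{document}
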